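\documentclass{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\CC}{\mathcal{C}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\nf}{nf}

\title{On the Infinity Flavor of Heegaard Floer Homology and the Cohomology Ring with Arbitrary Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

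\begin{document}
\maketitle

\begin{abstract}
In \cite{Lid}, Lidman proves that $HF^\infty(Y,\s)$ is determined by the integral cohomology ring of $Y$ when $\s$ is torsion. We find out which rings can replace the integers. First, $HF^\infty(Y,\s;\Z/m)$ depends only on the triple cup product form modulo $m$, and $HF^\infty(Y,\s;\Z)$ depends only on the profinite completion of $\pi_1(Y)$. Second, for an arbitrary commutative ring $R$, the cohomology ring over $R$ determines $HF^\infty(Y,\s;\F_p)$ if and only if every monic polynomial over $\F_p$ with a root in $R/pR$ has a root in $\F_p$. Thus the analogue of Lidman's theorem holds over a field exactly when that field has no finite subfield of non-prime order, and $\Z$ is the only ring of algebraic integers that determines $HF^\infty$. The reason is that the ranks of $HF^\infty$ count the rational points of finite \'etale schemes over $\F_p$.
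\end{abstract}

\section{Introduction}

Heegaard Floer theory assigns several groups to a closed, connected, oriented three-manifold $Y$ with a Spin$^c$ structure $\s$. Most of them carry delicate geometric information. The exception is $HF^\infty(Y,\s)$, which is governed by algebraic topology and which describes the other flavors in very high or very low degrees. All Spin$^c$ structures in this paper are torsion, so that $HF^\infty(Y,\s)$ is a relatively $\Z$-graded module over $\Z[U,U^{-1}]$. The relevant classical invariant is the triple cup product form
\[
\mu_Y\in\Lambda^3L_Y,\qquad L_Y=H_1(Y;\Z)/\mathrm{Tors}.
\]

Ozsv\'ath and Szab\'o \cite{OSprop} found a spectral sequence from $\Lambda^*H^1(Y;\Z)\otimes\Z[U,U^{-1}]$ to $HF^\infty(Y,\s)$, and conjectured that its only nonzero differential is contraction with $\mu_Y$ \cite[Conjecture 4.10]{OSplumb}. The homology of this contraction is Mark's \emph{cup homology} \cite{Mark}. Lidman \cite{Lid} used surgery to prove that the integral cohomology ring determines $HF^\infty(Y,\s)$. Kronheimer and Mrowka \cite{KM} described the monopole group $\overline{HM}(Y,\s)$, now known to be isomorphic to $HF^\infty(Y,\s)$ \cite{KLT}, as a twisted homology group of a torus. They showed that it depends only on $\mu_Y$ and that it agrees with cup homology over fields of characteristic zero. Building on this, Lin and Miller Eismeier \cite{LME} gave an explicit complex that computes it over $\Z$. Their differential is polynomial in the coefficients of $\mu_Y$, but unlike the conjectured one it depends on a choice of integral basis, a feature they single out as puzzling.

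Cup homology with coefficients in a ring $R$ visibly depends only on the isomorphism class of $\mu_Y$ over $R$. Our aim is to decide when the same is true of $HF^\infty$.

\begin{definition}
A \emph{form} is an element $\mu\in\Lambda^3L$, where $L$ is a free abelian group of finite rank. Let $R$ be a nonzero commutative ring. Forms $\mu\in\Lambda^3L$ and $\mu'\in\Lambda^3L'$ are \emph{$R$-equivalent} if some isomorphism $L\otimes R\to L'\otimes R$ takes $\mu$ to a unit multiple of $\mu'$. We say that $R$ \emph{determines} $HF^\infty(-;A)$ if
\[
HF^\infty(Y_1,\s_1;A)\cong HF^\infty(Y_2,\s_2;A)
\]
as relatively graded $A[U,U^{-1}]$-modules whenever $\mu_{Y_1}$ and $\mu_{Y_2}$ are $R$-equivalent.
\end{definition}

By Poincar\'e duality, $R$-equivalence of $\mu_{Y_1}$ and $\mu_{Y_2}$ is the same as isomorphism of the graded $R$-algebras $(H^*(Y_i;\Z)/\mathrm{Tors})\otimes R$. When $H_1(Y_i;\Z)$ is torsion-free, this algebra is $H^*(Y_i;R)$. In general one has to discard the torsion, since $L(p^2,1)$ and $S^1\times S^2$ have the same mod $p$ cohomology ring. In this language, Lidman's theorem says that $\Z$ determines $HF^\infty(-;\Z)$. We first weaken its hypothesis.

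\begin{theorem}\label{modm}
For every $m\geq2$, the ring $\Z/m$ determines $HF^\infty(-;\Z/m)$. If $\mu_{Y_1}$ and $\mu_{Y_2}$ are $\Z/m$-equivalent for all $m\geq 2$, then $HF^\infty(Y_1,\s_1;\Z)\cong HF^\infty(Y_2,\s_2;\Z)$.
\end{theorem}

Forms can be equivalent modulo every $m$ without being $\Z$-equivalent (Example~\ref{genus}). This weaker relation is the one that finite quotients of the fundamental group give access to.

\begin{corollary}\label{profinite}
If $\pi_1(Y_1)$ and $\pi_1(Y_2)$ have isomorphic profinite completions, then $HF^\infty(Y_1,\s_1;\Z)\cong HF^\infty(Y_2,\s_2;\Z)$.
\end{corollary}

Our main result says that Theorem~\ref{modm} accounts for every ring that determines $HF^\infty$ in characteristic $p$, and it identifies these rings.

\begin{theorem}\label{main}
Let $R$ be any nonzero commutative ring and $p$ any prime. The following are equivalent.
\begin{enumerate}
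\item[(i)] $R$ determines $HF^\infty(-;\F_p)$.
\item[(ii)] Any two $R$-equivalent forms are $\F_p$-equivalent.
\item[(iii)] Every monic polynomial in $\F_p[x]$ that has a root in $R/pR$ has a root in $\F_p$.
\end{enumerate}
If they fail, there are manifolds $Y_+$ and $Y_-$ with torsion-free homology such that $H^*(Y_+;R)\cong H^*(Y_-;R)$ as graded $R$-algebras, while the modules $HF^\infty(Y_\pm,\s_\pm;\F_p)$ have different ranks.
\end{theorem}

\begin{corollary}\label{rings}
\begin{enumerate}
\item[(a)] A field $K$ determines $HF^\infty(-;K)$ if and only if it contains no field $\F_{p^r}$ with $r\geq2$.
\item[(b)] The only subring of the algebraic integers that determines $HF^\infty(-;\Z)$ is $\Z$.
\item[(c)] A smooth $\Z$-algebra determines $HF^\infty(-;\Z)$ if and only if it satisfies \emph{(iii)} for every prime $p$.
\end{enumerate}
\end{corollary}

Write $h_p(Y)$ for the rank of $HF^\infty(Y,\s;\F_p)$ over $\F_p[U,U^{-1}]$.

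\begin{corollary}\label{noformula}
Let $p$ be a prime, let $\mathcal O$ be the ring of integers of a quadratic field in which $p$ is inert, and let $c>0$. There are manifolds $Y_\pm$ with $H^*(Y_+;\mathcal O)\cong H^*(Y_-;\mathcal O)$ and with isomorphic integral cup homology, such that $h_p(Y_+)>c\,h_p(Y_-)$.
\end{corollary}

So $HF^\infty(-;\F_p)$ is not the homology of any complex that is built from $\mu_Y$ in a way that respects isomorphisms and extension of scalars. This rules out cup homology, and with it every correction of the Ozsv\'ath--Szab\'o conjecture by further terms of that kind. It also shows that the choice of basis in \cite{LME} cannot be removed by such a formula. The closest earlier result is due to Faulkner Valiente and Miller Eismeier \cite{FM}, who showed that the mod $2$ cup homology and $HF^\infty$ of $\Sigma_4\times S^1$, although isomorphic, differ as representations of the mapping class group.

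The case $p=2$ of Corollary~\ref{noformula} is incompatible with Theorem 1.1 of the preprint \cite{Lid2}, which asserts that $HF^\infty$ and cup homology always agree mod $2$. We make no use of that preprint, and we have not located the source of the discrepancy in it. Example~\ref{fourteen} exhibits the discrepancy at $b_1=14$ by a short hand calculation.

Here is the plan. The Floer-theoretic input consists of the connected sum formula and the work of Kronheimer and Mrowka, which we recall in Section~\ref{review}. Theorem~\ref{modm} follows from it fairly quickly, in Section~\ref{reducing}. The implication (iii)$\Rightarrow$(ii) is an application of Lang's theorem and is left to the last section. Most of the work goes into (i)$\Rightarrow$(iii). To a product $E$ of finite fields we attach model manifolds $M_{E,g}$, whose forms are Galois twists of the form of a connected sum of copies of $\Sigma_g\times S^1$. We bound their ranks from below using covering spaces and from above using modular representation theory. As $g\to\infty$, the bounds become close enough to recover the number of homomorphisms $E\to\F_p$. A stabilization then converts equivalences over $R/pR$ into equivalences over $R$.

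\section{Review of Twisted Cohomology}\label{review}

We use the twisting sequences of \cite{LME}. Let $C^*(X;A)$ be the normalized singular cochain algebra of a space $X$ with coefficients in a commutative ring $A$. Let $T$ be a variable of degree $-2$, and form the differential graded algebra
\[
\CC^n(X;A)=\prod_{j\in\Z}C^{n+2j}(X;A)\,T^j.
\]
A \emph{twisting sequence} is an element $\theta=\theta_3T+\theta_5T^2+\cdots$ of $\CC^1$ with $d\theta+\theta^2=0$. It gives a differential $x\mapsto dx+\theta x$ on $\CC^*$. For $u=1+u_2T+\cdots\in\CC^0$, left multiplication by $u$ is an isomorphism from the complex twisted by $\theta$ to the complex twisted by $u\theta u^{-1}-(du)u^{-1}$. We call these two sequences \emph{gauge equivalent}. The next lemma is standard; compare \cite[Section 1]{LME}.

\begin{lemma}\label{basic}
\begin{enumerate}
\item[(a)] If $f:X'\to X$ induces an isomorphism on $H^*(-;A)$, then it induces an isomorphism between the cohomologies twisted by $\theta$ and $f^*\theta$.
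\item[(b)] If $H^{2j+1}(X;A)=0$ for all $j\geq2$, then twisting sequences $\theta,\theta'$ with $[\theta_3]=[\theta_3']$ are gauge equivalent.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The filtration of the mapping cone by powers of $T$ is exhaustive and complete. Its quotients are copies of the untwisted cone, which is acyclic.

(b) Suppose $\theta\equiv\theta'$ modulo $T^j$, where $j\geq1$. The equation $d\theta+\theta^2=0$ shows that $\theta_{2j+1}-\theta'_{2j+1}$ is a cocycle, so by hypothesis it equals $dv$ for some $v$. After applying $u=1+vT^j$ to $\theta$, the sequences agree modulo $T^{j+1}$. The product of the successive elements $u$ converges.
\end{proof}

Regard $S^3$ as the group $SU(2)$, and let $\sigma$ generate $H^3(S^3;\Z)$. Fix an integral twisting sequence $\tau$ on $S^3$ with $[\tau_3]=\sigma$. One exists because the obstruction to choosing $\tau_{2j+1}$ lies in $H^{2j+2}(S^3;\Z)=0$. For $\zeta:X\to S^3$, let $\HH^*(X,\zeta;A)$ be the cohomology twisted by $\zeta^*\tau$. It is $2$-periodic, and by its \emph{rank} over a field we mean the sum of the dimensions in two consecutive degrees. By Lemma~\ref{basic}(a) applied to $[0,1]\times X$, homotopic maps give isomorphic groups.

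The torus $\T_L=\Hom(L,\mathbb R/\Z)$ has cohomology ring $\Lambda^*L$. We say that $\zeta:\T_L\to S^3$ \emph{represents} the form $\zeta^*\sigma$. A basis monomial is represented by a projection to a $3$-torus, followed by a map of degree one that sends the $2$-skeleton to $1\in S^3$. Pointwise multiplication of maps adds the forms. Hence every form is represented.

\begin{theorem}[Kronheimer--Mrowka, Kutluhan--Lee--Taubes]\label{model}
Let $\s$ be torsion and let $\zeta:\T_{L_Y}\to S^3$ be any map representing $\mu_Y$. Up to a shift in grading, $HF^\infty(Y,\s;\Z)\cong\HH^*(\T_{L_Y},\zeta;\Z)$ as $2$-periodic graded groups.
\end{theorem}

Let us explain how this is assembled from the literature. The Main Theorem of \cite{KLT} identifies $HF^\infty$ with $\overline{HM}$. By \cite[Section 35.1]{KM}, the latter is the coupled Morse homology of the Dirac family on $\T_{L_Y}$. This depends only on the class of the family in $K^1(\T_{L_Y})$, which has Chern character $\mu_Y$. The Chern character is injective for a torus, so the family is classified by $\zeta$ followed by $SU(2)\subset U(\infty)$. By \cite[Section 34.3]{KM}, the coupled Morse cohomology is then computed by simplicial cochains, twisted by the pullback of a cocycle representing $\sigma$ under a simplicial approximation of $\zeta$; see also the introduction of \cite{LME}. Restriction from singular to simplicial cochains is a multiplicative quasi-isomorphism, so the proof of Lemma~\ref{basic} identifies that group with ours. Neither sign conventions nor the passage from homology to cohomology affect the statement, because $T\mapsto-T$ changes the sign of $\tau_3$ and $\overline{HM}_*(Y)\cong\overline{HM}^*(-Y)$.

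Both $CF^\infty$ and the twisted complex consist of torsion-free groups. By universal coefficients, Theorem~\ref{model} therefore holds with $\Z/m$ coefficients too. Since $U$ is invertible, the graded groups determine the module $HF^\infty$.

We will use two further facts. Every form is $\mu_Y$ for some $Y$ with torsion-free homology (\cite{Sul}; see also \cite[Corollary 3.5]{CGO}). The group $HF^\infty$ of a connected sum is the homology of the tensor product over $\Z[U,U^{-1}]$ of the complexes $CF^\infty$ of the summands \cite[Theorem 6.2]{OSprop}. In particular, $h_p$ is multiplicative under connected sum.

\section{Reducing Modulo $m$}\label{reducing}

In a fixed basis, the mod $m$ reduction of the complex of \cite{LME} involves only the coefficients of $\mu_Y$ modulo $m$. The following lemma is a version of this observation that needs no formula.

\begin{lemma}\label{power}
Let $\zeta,\eta:X\to S^3$, and let $\lambda$ be an integer prime to $m$. The twisted complexes of $\zeta$ and of the pointwise product $\zeta^\lambda\eta^m$ are isomorphic over $\Z/m$.
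\end{lemma}
\begin{proof}
Define $w:S^3\times S^3\to S^3$ by $w(x,y)=x^\lambda y^m$. Then $w^*\sigma\equiv\lambda\,\mathrm{pr}_1^*\sigma$ modulo $m$. By Lemma~\ref{basic}(b), $w^*\tau$ is gauge equivalent over $\Z/m$ to the sequence obtained from $\mathrm{pr}_1^*\tau$ by substituting $\lambda T$ for $T$. Pull this equivalence back along $(\zeta,\eta)$, and note that the substitution is an automorphism of $\CC^*(X;\Z/m)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{modm}]
Write $\mu_i\in\Lambda^3L_i$ for the two forms, and suppose they are $\Z/m$-equivalent. Lifting an equivalence gives a homomorphism $\phi:L_1\to L_2$ that is invertible modulo $m$, an integer $\lambda$ prime to $m$, and a form $\nu$, with
\[
\mu_2=\lambda\,\phi(\mu_1)+m\nu.
\]
The dual map $f:\T_{L_2}\to\T_{L_1}$ is an isomorphism on mod $m$ cohomology. If $\zeta_1$ and $\eta$ represent $\mu_1$ and $\nu$, then $\zeta_2=(\zeta_1\circ f)^\lambda\eta^m$ represents $\mu_2$. Lemmas~\ref{basic}(a) and~\ref{power} give
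\begin{equation}\label{chain}
\HH^*(\T_{L_1},\zeta_1;\Z/m)\cong\HH^*(\T_{L_2},\zeta_1\circ f;\Z/m)\cong\HH^*(\T_{L_2},\zeta_2;\Z/m).
\end{equation}
Theorem~\ref{model} now proves the first statement.

The second statement needs a little care, because the mod $m$ groups of a $2$-periodic complex do not reveal the parity of the degree in which its torsion lies. Let $e\geq1$ annihilate the torsion of both groups $HF^\infty(Y_i,\s_i;\Z)$, put $l=2e$, and carry out the construction above with $m=l^2$. The chain maps in (\ref{chain}) can be reduced modulo $l$, and they remain quasi-isomorphisms for the same reasons. Thus the images of the reduction maps
\[
\HH^j(\T_{L_i},\zeta_i;\Z/l^2)\to\HH^j(\T_{L_i},\zeta_i;\Z/l),\qquad i=1,2,
\]
are isomorphic. On the $\mathrm{Tor}$ terms of the universal coefficient sequences, reduction is multiplication by $l$, which is zero. So the image is $G/lG$, where $G=\HH^j(\T_{L_i},\zeta_i;\Z)$. This group $G$ is finitely generated, say of rank $r$, and $G/lG\cong(\Z/2e)^r\oplus\mathrm{Tors}(G)$. We recover $r$ from $e(G/lG)\cong(\Z/2)^r$, and then $\mathrm{Tors}(G)$ by cancellation. Hence the integral groups agree in every degree $j$.
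\end{proof}

\begin{example}\label{genus}
Let $L=\Z x\oplus\Z y\oplus V_1\oplus V_2$, where $V_i=\Z^4$ carries the standard symplectic element $\omega_i\in\Lambda^2V_i$. For $a=1,2$, put
\[
\mu_a=c_1\wedge\omega_1+c_2\wedge\omega_2,\qquad c_1=x,\quad c_2=ax+5y.
\]
The substitution $y\mapsto y+x/5$ takes $\mu_1$ to $\mu_2$ over $\Z[1/5]$, and $y\mapsto y/2$, $\omega_2\mapsto2\omega_2$ does so over $\Z[1/2]$. So the forms are equivalent modulo every $m$. On the other hand, the decomposable elements among the contractions of $\mu_a$ with rational covectors make up the union of $c_1\wedge(V_1\otimes\Q)$ and $c_2\wedge(V_2\otimes\Q)$. A $\Z$-equivalence would therefore match the sets $\{\pm c_1,\pm c_2\}$ of the two forms. This is impossible, since $c_2\equiv\pm c_1$ modulo $5L$ for $a=1$ but not for $a=2$.
\end{example}

\begin{proof}[Proof of Corollary~\ref{profinite}]
By \cite[Theorem A]{WZ}, the two manifolds have the same number of $S^1\times S^2$ summands, and their irreducible summands can be paired off so that the profinite completions match. A $2$-periodic complex of finitely generated free abelian groups is determined up to periodic homotopy equivalence by its homology. So the connected sum formula reduces us to irreducible $Y_1$ and $Y_2$. They have the same first Betti number, and if it is zero then both forms are trivial. Otherwise both manifolds are aspherical. Closed three-manifold groups are good in the sense of Serre, meaning that they have the same cohomology with finite coefficients as their profinite completions (see \cite[Section 1.2]{WZ}). We obtain ring isomorphisms $H^*(Y_1;\Z/p^k)\cong H^*(Y_2;\Z/p^k)$, compatible as $k$ varies. Passing to the limit and dividing by torsion shows that the forms are equivalent over the $p$-adic integers for every $p$. Now apply Theorem~\ref{modm}.
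\end{proof}

\section{Model Manifolds}\label{models}

Fix a prime $p$. By Theorem~\ref{modm}, $h_p(Y)$ depends only on the reduction of $\mu_Y$ modulo $p$. We may therefore write $h_p(\mu)$ for a form $\mu$ over $\Z$ or over $\F_p$.

Let $E$ be a finite \'etale $\F_p$-algebra, that is, a finite product of finite fields of characteristic $p$. Let $t,u_1,v_1,\ldots,u_g,v_g$ be the coordinates on $E^{2g+1}$. Then
\[
\mu_{E,g}=\Tr_{E/\F_p}\circ\Big(t\wedge\sum_{j=1}^gu_j\wedge v_j\Big)
\]
is an alternating trilinear function on the $\F_p$-vector space $E^{2g+1}$. We view it as an element of the third exterior power of the dual space. Let $M_{E,g}$ be any three-manifold whose form reduces to $\mu_{E,g}$. For instance, we can take $M_{\F_p,g}=\Sigma_g\times S^1$ and $M_{E\times E',g}=M_{E,g}\#M_{E',g}$. The trace commutes with base change. So for any $\F_p$-algebra $S$, an isomorphism of $S$-algebras $E\otimes S\cong E'\otimes S$ identifies $\mu_{E,g}$ with $\mu_{E',g}$ over $S$.

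In particular, over $\overline{\F}_p$ the form $\mu_{E,g}$ remembers nothing about $E$ except its dimension. We will show that $HF^\infty$ remembers more. Normalize the rank by setting
\[
\rho(E,g)=\log h_p(M_{E,g})-(\dim_{\F_p}E)\log\frac{2\cdot4^g}{p}.
\]

\begin{theorem}\label{count}
We have $\rho(\F_p,g)>0$, and for every finite \'etale $\F_p$-algebra $E$,
\[
\lim_{g\to\infty}\frac{\rho(E,g)}{\rho(\F_p,g)}=\#\{\text{ring homomorphisms }E\to\F_p\}.
\]
\end{theorem}

The proof takes up the next three sections.

\section{Bounding the Rank}

Let $V$ be a free module of finite rank over a commutative ring. The map $(x,y)\mapsto1+x\wedge y$, with values in the abelian group of even units of $\Lambda^*V$, is biadditive, balanced and alternating. It therefore defines a homomorphism $\exp$ on $\Lambda^2V$, which commutes with base change and with linear maps. Over $\Z$ it is given by $\exp(\omega)=\sum_j\omega^j/j!$.

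\begin{proposition}\label{bounds}
Let $L=\Z t_1\oplus\cdots\oplus\Z t_d\oplus V$ and $\mu=\sum_it_i\wedge\omega_i$, with $\omega_i\in\Lambda^2V$. Let the $i$th generator of $\Z^d$ act on $\Lambda^*V$ as multiplication by $\exp(\omega_i)$. Then
\[
p^{-d}\,2^{\rk L}\leq h_p(\mu)\leq\dim H^*(\Z^d;\Lambda^*V\otimes\F_p).
\]
The second inequality is an equality when $d=1$.
\end{proposition}

For $\Sigma_g\times S^1$, the exponential already appears in the work of Jabuka and Mark \cite{JM}; see also \cite{LME,FM}. We obtain it as a monodromy. Let $\varphi:F\to\Omega S^3$ be a map from a path-connected space, with adjoint $\widehat\varphi:[0,1]\times F\to S^3$. Since our cochains are normalized, $\widehat\varphi^*\tau$ vanishes on both ends. By Lemma~\ref{basic}(a), the restrictions $i_0^*$ and $i_1^*$ to the ends are isomorphisms from $\HH^*([0,1]\times F,\widehat\varphi;A)$ to the untwisted cohomology of $\CC^*(F;A)$. Put $\Pi_\varphi=i_1^*(i_0^*)^{-1}$.

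\begin{lemma}\label{monodromy}
Let $F$ be a torus, and suppose that $\widehat\varphi^*\sigma\in H^3([0,1]\times F,\{0,1\}\times F;\Z)$ is the suspension of $\omega\in H^2(F;\Z)$. For any coefficients, $\Pi_\varphi$ is multiplication by $\exp(\pm\omega T)$, where the sign is universal.
\end{lemma}
\begin{proof}
First let $F$ be arbitrary. The twisted differential is compatible with right multiplication by cocycles pulled back from $F$. So $\Pi_\varphi$ is multiplication by
\[
c(\varphi)=\Pi_\varphi(1)=1+c_1T+c_2T^2+\cdots,\qquad c_j\in H^{2j}(F;A).
\]
This class is natural in $F$ and in $A$. Cutting the interval in half shows that $c(\varphi*\varphi')=c(\varphi)c(\varphi')$, where $*$ is concatenation of loops.

Now $H^*(\Omega S^3;\Q)=\Q[x]$, with $x$ primitive of degree $2$. The class of the identity map of $\Omega S^3$ is thus a power series $C(xT)$ with constant term $1$. The product formula for the two projections of $\Omega S^3\times\Omega S^3$ gives $C(a+b)=C(a)C(b)$. Hence $c(\varphi)=\exp(c_1T)$ rationally, for every $\varphi$. For a torus, whose cohomology is torsion-free, this also holds integrally.

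Finally, a twisted cocycle $1+u_2T+\cdots$ on $[0,1]\times F$ satisfies $du_2=-\widehat\varphi^*\tau_3$. So the connecting homomorphism of the pair takes $(0,c_1)\in H^2(\{0,1\}\times F)$ to $-\widehat\varphi^*\sigma$, which says that $c_1=\pm\omega$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{bounds}]
Write $\T_L=B\times F$ with $B=(\mathbb R/\Z)^d$ and $F=\T_V$, and use $\F_p$ coefficients. The construction in Section~\ref{review} gives maps $\zeta_i:(\mathbb R/\Z)\times F\to S^3$ that represent $t_i\wedge\omega_i$ and send $\{0\}\times F$ to $1$. Then $\zeta(b,z)=\zeta_1(b_1,z)\cdots\zeta_d(b_d,z)$ represents $\mu$.

For the upper bound, take a finite good cover of $B$. The twisted complex of $B\times F$ maps to the \v{C}ech complex formed from the twisted complexes of the sets $O\times F$, where $O$ runs over the nonempty intersections in the cover. Without the twist this map is a quasi-isomorphism by Mayer--Vietoris, and the proof of Lemma~\ref{basic}(a) shows that it remains one. That lemma also shows that restriction from $O\times F$ to any fiber $\{b\}\times F$ with $b\in O$ is an isomorphism. So the twisted cohomologies of the fibers form a local system on $B$, and there is a spectral sequence from the cohomology of this local system to $\HH^*(\T_L,\zeta;\F_p)$. The fiber over $0$ is $\Lambda^*V\otimes\F_p[T,T^{-1}]$. Over the $i$th coordinate circle $\zeta$ restricts to $\zeta_i$, so the monodromy there is $\exp(\pm\omega_iT)$ by Lemma~\ref{monodromy}. The automorphism $-1$ of $\Z^d$ absorbs the sign, and the upper bound follows. If $d=1$, the $E_2$ page has only two adjacent columns, and the spectral sequence collapses.

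For the lower bound, let $f:\T_L\to\T_L$ be the $p$-fold cyclic cover that multiplies one coordinate of $B$ by $p$. A generating deck transformation $s$ acts on the twisted complex of $\zeta\circ f$, whose groups are products of copies of $\F_p[s]/(s-1)^p$. This complex is filtered by the subcomplexes $K_j=\ker(s-1)^j$, for $0\leq j\leq p$. The map $(s-1)^{j-1}$ identifies $K_j/K_{j-1}$ with $K_1$, which is the twisted complex of $\zeta$. Hence $h_p(f^*\mu)\leq p\,h_p(\mu)$. Doing this for each coordinate in turn gives $h_p(p\mu)\leq p^dh_p(\mu)$. By Theorem~\ref{modm}, $h_p(p\mu)=h_p(0)=2^{\rk L}$.
\end{proof}

\section{Example: $\Sigma_g\times S^1$}

We now treat $E=\F_p$, in a way that will carry over to the other models. Let $\Bbbk=\overline{\F}_p$. Let $P_j$ be the space of polynomials in $\Bbbk[z]$ of degree at most $j$, on which the additive group of $\Bbbk$ acts by translation. Let $N_g$ be the exterior algebra over $\Bbbk$ on $u_1,v_1,\ldots,u_g,v_g$, with $a\in\Bbbk$ acting as multiplication by
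\[
\exp\Big(a\sum_ju_j\wedge v_j\Big)=\prod_j(1+a\,u_j\wedge v_j).
\]
Then $N_g\cong(P_1\oplus P_0\oplus P_0)^{\otimes g}$.

\begin{lemma}\label{split}
As a representation of the additive group, $N_g\cong N_g'\oplus(P_{p-1}\otimes Q_g)$ for some $Q_g$, where $N_g'$ is a nonzero direct sum of representations $P_j$ with $j\leq p-2$.
\end{lemma}
\begin{proof}
For $1\leq j\leq p-2$ we have the Clebsch--Gordan decomposition $P_j\otimes P_1\cong P_{j+1}\oplus P_{j-1}$. To see this, view the left side as polynomials in $z,w$ of bidegree at most $(j,1)$. Setting $w=z$ maps it onto $P_{j+1}$ with kernel $(w-z)P_{j-1}$, and $f\mapsto f(z)+(w-z)f'(z)/(j+1)$ is an equivariant section. The decomposition of $N_g$ follows by induction from $N_0=P_0$. At each step $N'_{g+1}$ contains two copies of $N'_g$, so it is nonzero.
\end{proof}

Put $\delta_g=4^{-g}\dim N_g'$, so that $0<\delta_g\leq1$.

\begin{proposition}\label{surface}
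$\rho(\F_p,g)\geq\delta_g/p$.
\end{proposition}
\begin{proof}
By the case $d=1$ of Proposition~\ref{bounds}, $h_p(\Sigma_g\times S^1)$ is twice the number of Jordan blocks of $1\in\F_p$ acting on $N_g$. The representation $P_{p-1}$ is the space of all functions on $\F_p$. Thus $P_{p-1}\otimes Q_g$ is free over the group algebra of $\F_p$, and its blocks have size $p$. The blocks of $N_g'$ have size at most $p-1$. Therefore
\[
h_p(\Sigma_g\times S^1)\geq2\cdot4^g\Big(\frac{1-\delta_g}{p}+\frac{\delta_g}{p-1}\Big)=\frac{2\cdot4^g}{p}\Big(1+\frac{\delta_g}{p-1}\Big).
\]
Now use $\log(1+x)\geq x/(1+x)$.
\end{proof}

\begin{remark}\label{modtwo}
For $p=2$ we have $\delta_g=2^{-g}$ and the displayed inequality is an equality. This recovers the formula $h_2(\Sigma_g\times S^1)=4^g+2^g$ of \cite{JM}.
\end{remark}

\section{Counting Points and the Calculation for $M_{E,g}$}

Let $q=p^d$ and let $G$ be the additive group of $\F_q\subset\Bbbk$. We want to show that for $d\geq 2$ the rank of $M_{\F_q,g}$ is much closer to the lower bound of Proposition~\ref{bounds} than the rank of $\Sigma_g\times S^1$ is.

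A finite-dimensional $\Bbbk G$-module $W$ is the sum of a free module and a module with no free summand, its \emph{non-free part}. By the Krull--Schmidt theorem, the non-free part is well defined up to isomorphism and is additive. For $W\neq0$, let $\nf(W)\in[0,1]$ be its dimension divided by $\dim W$. The tensor product of a free module with any module is free, so
\begin{equation}\label{submult}
\nf(W\otimes W')\leq\nf(W)\nf(W').
\end{equation}
The next lemma is a special case of a general property of faithful representations (see \cite{BS}).

\begin{lemma}\label{mostlyfree}
$\nf(N_g)\to0$ as $g\to\infty$.
\end{lemma}
\begin{proof}
The module $P_{q-1}$ is the space of functions on $G$, so it is free. It is a quotient of $P_1^{\otimes(q-1)}$ by multiplication of polynomials, and hence a summand of $N_{q-1}$. Thus $\nf(N_{q-1})<1$, and we apply (\ref{submult}).
\end{proof}

For a $\Bbbk G$-module $W$, let $W^{(i)}$ be the module on which $a$ acts as $a^{p^i}$ acts on $W$. Since Frobenius is an automorphism of $G$, we have $\nf(W^{(i)})=\nf(W)$. Put
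\[
W_g=N_g^{(0)}\otimes N_g^{(1)}\otimes\cdots\otimes N_g^{(d-1)}.
\]
Choose an $\F_p$-basis $a_1,\ldots,a_d$ of $\F_q$, and let $\Z^d$ act through the corresponding surjection $\Z^d\to G$.

\begin{lemma}\label{identify}
$(2\cdot4^g/p)^d\leq h_p(M_{\F_q,g})\leq\dim_\Bbbk H^*(\Z^d;W_g)$.
\end{lemma}
\begin{proof}
Write $t=\sum_la_lt_l$, where the $t_l$ take values in $\F_p$. Then $\mu_{\F_q,g}=\sum_lt_l\wedge\overline\omega_l$, where $\overline\omega_l=\Tr\circ(a_l\sum_ju_j\wedge v_j)$. Choose a free abelian group $V$ reducing to the $\F_p$-dual of $\F_q^{2g}$, and lifts $\omega_l\in\Lambda^2V$ of the $\overline\omega_l$. Proposition~\ref{bounds} applies, with $\rk L=d(2g+1)$.

It remains to identify the module. The space $V\otimes\Bbbk=\Hom_{\F_p}(\F_q^{2g},\Bbbk)$ has a basis consisting of the functions $u_{ij}=u_j^{p^i}$ and $v_{ij}=v_j^{p^i}$, for $0\leq i<d$. In this basis $\overline\omega_l=\sum_{i,j}a_l^{p^i}u_{ij}\wedge v_{ij}$, so
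\[
\exp(\overline\omega_l)=\prod_{i=0}^{d-1}\prod_{j=1}^g\big(1+a_l^{p^i}u_{ij}\wedge v_{ij}\big).
\]
This is the action of $a_l$ on $W_g$.
\end{proof}

\begin{lemma}\label{key}
$\nf(W_g)\leq d\,\delta_g\nf(N_g)^{d-1}$.
\end{lemma}
\begin{proof}
The map $f_0\otimes\cdots\otimes f_{d-1}\mapsto\prod_if_i(z^{p^i})$ is an isomorphism
\begin{equation}\label{steinberg}
P_{p-1}^{(0)}\otimes\cdots\otimes P_{p-1}^{(d-1)}\cong P_{q-1}.
\end{equation}
Indeed, it is equivariant because $(z+a)^{p^i}=z^{p^i}+a^{p^i}$, and it is bijective on monomials by base $p$ expansion. (This is the usual factorization of the Steinberg module.) So the left side of (\ref{steinberg}) is free.

Decompose each factor of $W_g$ as in Lemma~\ref{split} and expand. The term $\bigotimes_i(P_{p-1}\otimes Q_g)^{(i)}$ is free by (\ref{steinberg}). Group the other terms by the first index $i$ at which $N_g'$ occurs. The $i$th group is a direct summand of
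\[
(N_g')^{(i)}\otimes\bigotimes_{l\neq i}N_g^{(l)}.
\]
This module has dimension $\delta_g4^{gd}$, so by (\ref{submult}) its non-free part has dimension at most $\delta_g4^{gd}\nf(N_g)^{d-1}$. Sum over $i$ and divide by $\dim W_g=4^{gd}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{count}]
Positivity of $\rho(\F_p,g)$ follows from Proposition~\ref{surface}. Both $\rho(E,g)$ and the number of homomorphisms to $\F_p$ are additive under products of algebras. So it suffices to show that the limit is zero for $E=\F_q$ with $d\geq2$.

By Shapiro's lemma, $H^*(\Z^d;\Bbbk G)\cong H^*(p\Z^d;\Bbbk)$ has dimension $2^d$. For any module $W$, the Koszul complex gives $\dim H^*(\Z^d;W)\leq2^d\dim W$. Applying these to the free and non-free parts of $W_g$, we find
\[
\dim H^*(\Z^d;W_g)\leq(2\cdot4^g/p)^d\big(1+q\nf(W_g)\big).
\]
Lemmas~\ref{identify} and~\ref{key} now give $0\leq\rho(\F_q,g)\leq qd\,\delta_g\nf(N_g)^{d-1}$. By Proposition~\ref{surface},
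\[
0\leq\frac{\rho(\F_q,g)}{\rho(\F_p,g)}\leq pqd\,\nf(N_g)^{d-1}.
\]
Since $d\geq2$, the right side tends to zero by Lemma~\ref{mostlyfree}.
\end{proof}

\begin{example}\label{fourteen}
Take $p=2$, $q=4$ and $g=3$, so that $b_1=14$. We have
\[
N_3\cong8P_0\oplus12P_1\oplus6P_1^{\otimes2}\oplus P_1^{\otimes3}.
\]
By (\ref{steinberg}), the terms $P_1^{\otimes r}\otimes(P_1^{\otimes s})^{(1)}$ of $W_3$ with $r,s\geq1$ are free. They have total dimension $56^2$, and contribute $56^2$ to $\dim H^*(\Z^2;W_3)$. The module $P_1^{\otimes r}$ is self-dual and its cohomology has Euler characteristic zero, so the dimension of its cohomology is four times that of its coinvariants. It is isomorphic to $\Bbbk[x_1,\ldots,x_r]/(x_i^2)$, with $a$ acting by $\prod_i(1+ax_i)$. For $r\leq3$, using the three nonzero values of $a$, the coinvariants are the quotient by the elementary symmetric polynomials. They have dimensions $1,1,2,3$ for $r=0,1,2,3$. The same holds for the Frobenius twists. Therefore
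\[
h_2(M_{\F_4,3})\leq56^2+4\cdot8^2+2\cdot8\cdot4\,(12\cdot1+6\cdot2+3)=5120.
\]
By Remark~\ref{modtwo}, the connected sum of two copies of $\Sigma_3\times S^1$ has $h_2=72^2=5184$. The two forms are $\F_4$-equivalent, so the two manifolds have the same mod $2$ cup homology.
\end{example}

\section{Calculations for Arbitrary Rings}

The models give forms that are equivalent over rings of characteristic $p$. To reach other rings, we add $p$ times a form that can absorb any error term.

\begin{proposition}\label{lift}
Let $\nu_+,\nu_-\in\Lambda^3\Z^n$. There are a free abelian group $L=\Z^n\oplus L'$ and forms $\mu_\pm\in\Lambda^3L$, with $\mu_\pm\equiv\nu_\pm$ modulo $p$, that have the following property. If $R$ is a commutative ring and some element of $GL_n(R/pR)$ takes $\nu_+$ to $\nu_-$, then some automorphism of $L\otimes R$ takes $\mu_+$ to $\mu_-$.
\end{proposition}
\begin{proof}
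Let $D=\Z^n\oplus\Z^n$, with basis $e_1,\ldots,e_{2n}$, and place $\nu_\pm$ on the first summand. Let $L=D\oplus(\Lambda^2D)^*$, and let $z_{ij}$, for $i<j$, be the basis dual to $e_i\wedge e_j$. Define
\[
\Xi=\sum_{i<j}z_{ij}\wedge e_i\wedge e_j,\qquad\mu_\pm=\nu_\pm+p\,\Xi.
\]
Suppose $\phi\in GL_n(R/pR)$ takes $\nu_+$ to $\nu_-$. By Whitehead's lemma, $\phi\oplus\phi^{-1}$ is a product of elementary matrices, so it lifts to an automorphism $\psi$ of $D\otimes R$. Then
\[
\nu_-=\psi(\nu_+)+p\sum_{i<j<l}r_{ijl}\,e_i\wedge e_j\wedge e_l
\]
for some $r_{ijl}\in R$. The automorphism of $L\otimes R$ induced by $\psi$ fixes $\Xi$, because $\Xi$ is the image of the canonical element of $(\Lambda^2D)^*\otimes\Lambda^2D$. So it takes $\mu_+$ to $\psi(\nu_+)+p\,\Xi$. The automorphism that fixes $D$ and sends $z_{ij}$ to $z_{ij}+\sum_{l>j}r_{ijl}e_l$ takes this form to $\mu_-$.
\end{proof}

For the opposite direction we need a purely algebraic statement, whose proof is in Section~\ref{descentproof}. Let $\mathbb W_k(S)$ be the ring of $p$-typical Witt vectors of length $k$, so that $\mathbb W_1(S)=S$ and $\mathbb W_k(\F_p)=\Z/p^k$.

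\begin{lemma}[Descent]\label{descent}
Let $S$ be a commutative $\F_p$-algebra such that every monic polynomial in $\F_p[x]$ with a root in $S$ has a root in $\F_p$. Then $S\neq0$, and any two $\mathbb W_k(S)$-equivalent forms are $\Z/p^k$-equivalent.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{main}]
Put $S=R/pR$. Lemma~\ref{descent} with $k=1$ gives (iii)$\Rightarrow$(ii), and Theorem~\ref{modm} gives (ii)$\Rightarrow$(i). It remains to construct $Y_\pm$ when (iii) fails.

Let $f\in\F_p[x]$ be monic, with a root in $S$ but none in $\F_p$. Multiplying by $x^p-x+1$ if necessary, we may assume that $f$ is not constant. There is a ring homomorphism $\F_p[x]/(f)\to S$. Its domain is a product of finite local rings. Each of these contains a copy of its residue field, which is larger than $\F_p$, and hence contains $\F_{p^\ell}$ for some prime $\ell$. Let $n$ be the product of the distinct primes $\ell$ that occur. Call a divisor of $n$ \emph{positive} or \emph{negative} according to whether it has an even or odd number of prime factors, and set
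\[
E_+=\prod_{d\text{ positive}}(\F_{p^d})^{n/d},\qquad E_-=\prod_{d\text{ negative}}(\F_{p^d})^{n/d}.
\]

Fix a prime $\ell\mid n$. The divisors of $n$ fall into pairs $\{d,d\ell\}$ with $\ell\nmid d$, and each pair has one positive and one negative member. As $\F_{p^\ell}$-algebras,
\[
(\F_{p^d})^{n/d}\otimes\F_{p^\ell}\cong(\F_{p^{d\ell}})^{n/d}\cong(\F_{p^{d\ell}})^{n/(d\ell)}\otimes\F_{p^\ell}.
\]
So $E_+$ and $E_-$ have the same dimension and become isomorphic over each $\F_{p^\ell}$. They therefore become isomorphic over each local factor of $\F_p[x]/(f)$, hence over $\F_p[x]/(f)$, and hence over $S$. For every $g$, it follows that an invertible matrix over $S$ takes $\mu_{E_+,g}$ to $\mu_{E_-,g}$.

On the other hand, $E_+$ has $n$ homomorphisms to $\F_p$ and $E_-$ has none. By Theorem~\ref{count}, we can choose $g$ with $h_p(\mu_{E_+,g})>h_p(\mu_{E_-,g})$. Let $\nu_\pm$ be integral lifts of $\mu_{E_\pm,g}$, let $\mu_\pm$ be the forms given by Proposition~\ref{lift}, and realize these by manifolds $Y_\pm$ with torsion-free homology. Then $H^*(Y_+;R)\cong H^*(Y_-;R)$. Theorem~\ref{modm} and the connected sum formula give
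\[
h_p(Y_\pm)=2^{\rk L'}h_p(\mu_{E_\pm,g}),
\]
so $h_p(Y_+)>h_p(Y_-)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{rings}]
(a) In characteristic zero, $HF^\infty(Y,\s;K)$ is cup homology with coefficients in $K$ \cite[Section 35.1]{KM}, which depends only on the $K$-equivalence class of $\mu_Y$. In characteristic $p$, it is $HF^\infty(Y,\s;\F_p)\otimes K$. By considering minimal polynomials, we see that (iii) holds exactly when $\F_p$ is algebraically closed in $K$.

(b) Any other subring contains a root of an irreducible monic $f\in\Z[x]$ of degree at least $2$. By the theorems of Jordan and Chebotarev, there are infinitely many primes $p$ such that $f$ has no root in $\F_p$ \cite{Serre}. Condition (iii) fails at these primes. Since $HF^\infty(Y,\s;\Z)$ determines $h_p(Y)$, the subring does not determine $HF^\infty(-;\Z)$.

(c) Necessity follows as in (b). Suppose that $R$ is smooth and satisfies (iii) for every $p$. The surjection $\mathbb W_k(R/pR)\to R/pR$ has nilpotent kernel, so by smoothness $R\to R/pR$ lifts to a homomorphism $R\to\mathbb W_k(R/pR)$. By Lemma~\ref{descent}, $R$-equivalent forms are equivalent modulo every prime power, and so modulo every $m$. Apply Theorem~\ref{modm}.
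\end{proof}

\begin{proof}[Proof of Corollary~\ref{noformula}]
Since $\mathcal O/p\mathcal O=\F_{p^2}$, condition (iii) fails. The proof of Theorem~\ref{main} gives $Y_\pm$ with $h_p(Y_+)>h_p(Y_-)$, and an isomorphism over $\mathcal O$ taking $\mu_{Y_+}$ exactly to $\mu_{Y_-}$. Replacing each manifold by a connected sum of many copies of itself preserves the second property and makes the ratio of the ranks exceed $c$. The two cup complexes become isomorphic after tensoring with $\mathcal O$, which as a group is $\Z^2$. So in each degree the integral cup homology groups $G_\pm$ satisfy $G_+^2\cong G_-^2$. As they are finitely generated, $G_+\cong G_-$.
\end{proof}

\begin{remark}
The counterpart of Theorem~\ref{main} in characteristic zero is immediate from \cite{KM}: $R$ determines $HF^\infty(-;\Q)$ exactly when $R$ has characteristic zero. Indeed, such a ring maps to a field of characteristic zero. If instead $mR=0$, then the forms $0$ and $m\,e_1\wedge e_2\wedge e_3$ on $\Z^3$ are $R$-equivalent, with rational ranks $8$ and $6$. Thus the question is settled for every ring $R$ and every coefficient field. For coefficients in $\Z$, we do not know whether the smoothness hypothesis in Corollary~\ref{rings}(c) can be weakened to flatness.
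\end{remark}

\section{Proof of the Descent Lemma}\label{descentproof}

We use the following result from the theory of algebraic groups \cite{Lang}.

\begin{theorem}[Lang]\label{lang}
Let $\Gamma$ be a smooth connected algebraic group over $\F_p$, with Frobenius $\mathrm{Fr}$. Every element of $\Gamma(\overline{\F}_p)$ has the form $y\,\mathrm{Fr}(y)^{-1}$ for some $y\in\Gamma(\overline{\F}_p)$.
\end{theorem}

\begin{proof}[Proof of Lemma~\ref{descent}]
The polynomial $x^p-x+1$ has a root in the zero ring but not in $\F_p$, so $S\neq0$. Hence $\mathbb W_k(S)$-equivalent forms $\mu,\mu'$ are defined on groups of the same rank, and we may take both in $\Lambda^3\Z^n$.

Following Greenberg \cite{Gre}, consider the functor
\[
\mathcal G(A)=GL_n(\mathbb W_k(A))\times\mathbb W_k(A)^\times
\]
on commutative $\F_p$-algebras. The Witt operations are polynomial, so $\mathcal G$ is an affine group scheme of finite type over $\F_p$. It acts on forms by $(\phi,\lambda)\cdot\mu=\lambda\phi(\mu)$. The stabilizer $\Gamma$ of $\mu$ is a closed subgroup scheme, and the elements taking $\mu$ to $\mu'$ form a closed subscheme $X$. We know that $X(S)$ is nonempty, and we must find a point of $X(\F_p)$.

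We claim that some connected component of $X$ is geometrically connected. If a component splits into $r$ components over $\overline{\F}_p$, then its coordinate ring contains $\F_{p^r}$. Suppose that $r\geq2$ for every component. Choosing a generator of this field on each component gives a regular function $\alpha$ on $X$. It is a root of the product $f$ of the minimal polynomials of the generators, and $f$ has no root in $\F_p$. But the value of $\alpha$ at a point of $X(S)$ is a root of $f$ in $S$. This contradiction proves the claim.

Let $X_0$ be a geometrically connected component, and choose $x\in X_0(\overline{\F}_p)$. Over $\overline{\F}_p$ we have $X=x\Gamma$. Hence $X_0(\overline{\F}_p)=x\,\Gamma^0(\overline{\F}_p)$, where $\Gamma^0$ is the reduced identity component of $\Gamma$. This is a smooth connected group, since $\F_p$ is perfect. As $X_0$ is defined over $\F_p$, we have $\mathrm{Fr}(x)=x\gamma$ for some $\gamma\in\Gamma^0(\overline{\F}_p)$. By Theorem~\ref{lang}, $\gamma=y\,\mathrm{Fr}(y)^{-1}$ for some $y\in\Gamma^0(\overline{\F}_p)$. Then $\mathrm{Fr}(xy)=x\gamma\,\mathrm{Fr}(y)=xy$. So $xy$ lies in $X(\F_p)$, and is an equivalence over $\mathbb W_k(\F_p)=\Z/p^k$.
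\end{proof}

\end{document}
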